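\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,latexsym,theorem}
\usepackage{enumerate}
\usepackage{a4wide}

\newenvironment{proof}{\noindent\textbf{Proof\ }}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
{\theorembodyfont{\rmfamily}\newtheorem{remark}{Remark}}

\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\average}[1]{\langle #1 \rangle}

\begin{document}

\title{The critical exponent of Darcy's permeability in a two-dimensional random porous medium}
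\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine how the permeability in Darcy's law vanishes at the percolation threshold. The medium is a planar array of pillars of random size, with the connectivity of site percolation on the triangular lattice, and the flow obeys the Stokes equations with no-slip conditions. For circular pillars, the permeability lies between two constant multiples of $(p-p_c)^{5/2}$, where $p$ is the probability that a throat is open. This is the exponent predicted for overlapping discs in the 1980s. It depends on the shape of the contacts: it equals $3-1/m$ for contacts of order $m\in[1,\infty]$, hence $2$ for corners and $3$ for flat faces. A finite sample follows the same law once its size exceeds the correlation length $(p-p_c)^{-4/3+o(1)}$. At the threshold, an $N\times N$ sample of discs has permeability of order $N^{-15/8+o(1)}$ with probability bounded away from zero.
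\end{abstract}

\section{Introduction}\label{sec:intro}

Let a closed set $\B\subset\R^2$, periodic or stationary random, be occupied by a solid. The slow flow driven through it by a constant force $\xi\in\R^2$ is the periodic, respectively stationary, solution of
\begin{alignat}{2}
 -\Delta u+\nabla q&=\xi&\quad&\text{in }\R^2\setminus\B,\label{cell1}\\
 \Div u&=0&&\text{in }\R^2\setminus\B,\\
 u&=0&&\text{on }\B.\label{cell3}
\end{alignat}
Its mean velocity is $\average{u}=K\xi$. The symmetric matrix $K$, called the permeability, is characterized by
\begin{equation}\label{defK}
 \xi\cdot K\xi=\sup\big\{2\average{\xi\cdot u}-\average{|\nabla u|^2}\ :\ \Div u=0,\ u=0\text{ on }\B\big\}.
\end{equation}
It is the coefficient of Darcy's equation $\Div(K(f-\nabla q^\ast))=0$, which describes the flow through the rescaled solid $\eps\B$ as $\eps\to0$. We refer to \cite{Tartar80,allaire89} for periodic media and to \cite{RT89,BK96} for random ones.

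In the periodic case this limit holds with the rate $\sqrt\eps$ \cite{shen22}, and Lozinski \cite{Loz26} has recently obtained this rate for Lipschitz geometries. His constants are controlled by John conditions on the fluid cells, which rule out narrow throats and tangential contacts. These features are unavoidable when a medium clogs. As its grains grow, the throats close one after another, and at a critical porosity $\phi_c$ the fluid ceases to percolate. The first question about Darcy's law in this regime is how $K$ tends to zero.

For a periodic array of discs, the throats close simultaneously, and lubrication theory gives the answer: a throat of width $w$ has conductance of order $w^{5/2}$ \cite{Keller64}. In a random medium, most throats stay wide, and the flow follows a fractal network whose mesh size diverges at $\phi_c$. For a lattice of equal conductors, the analogous exponent is numerically close to $1.31$ \cite{Grassberger99}. Kogut and Straley \cite{KS79} observed that it can change if very poor conductors are frequent enough. Halperin, Feng and Sen \cite{HFS85,FHS87} showed by scaling arguments that this happens for Stokes flow among randomly placed overlapping discs, the ``Swiss cheese'' model. Together with the analysis of Straley \cite{Straley82} and of Machta, Guyer and Moore \cite{MGM86}, their work predicts
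\begin{equation}\label{HFS}
 K\asymp(\phi-\phi_c)^{5/2}.
\end{equation}
Finite element computations \cite{RMVK} agree with \eqref{HFS}. On the rigorous side, there are inequalities between transport exponents and geometric exponents of lattice models \cite{CC86}. We know of no percolating porous medium, in dimension two or three, for which the exponent of the permeability has been determined rigorously.

In this article we prove \eqref{HFS}, with matching upper and lower bounds, for a lattice version of the Swiss cheese model. It is a triangular array of discs in which one disc out of four has a random radius. The arrangement is chosen so that the connectivity is that of site percolation on the triangular lattice, whose arm exponents are known \cite{SW01}. We do not treat Poisson distributed discs. The pillars need not be round or smooth, and we obtain a different exponent for each order of contact between them. We also estimate the permeability of finite periodic samples, both inside and outside the critical window.

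The proof follows the picture of critical path analysis \cite{AHL71}: in a square whose side is the correlation length, the resistance should come from a bounded number of narrow throats. The count of the throats that no path can avoid is classical \cite{Coniglio81,Kesten87}. The difficulty is to find one path that is short and that also avoids nearly all the other narrow throats, of every width at once. The lowest crossing of the square is short enough \cite{MZ05}, but it passes through a diverging number of the narrowest throats. We therefore first prune the medium, scale by scale, closing the narrow throats that have a local bypass. We then take an extremal path in what is left, and show that it is essentially no longer than the lowest crossing. The pruning is a localized form of the reverse-delete algorithm for spanning trees. Local detours around the lowest crossing were used for another purpose in \cite{DHS17}, and our main probabilistic input is the near-critical stability of arm events \cite{DSV09,GPSa,GPSb}. The reduction of the Stokes problem to a discrete one is in the spirit of network approximations \cite{BP98}.

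\section{Assumptions and main result}\label{sec:main}

Let $\T=\{2i+2je^{\mathrm i\pi/3}:(i,j)\in\Z^2\}$ be the triangular lattice of spacing $2$. We denote its sites by $v$, its edges by $e$ and its triangular faces by $f$. The sites and the midpoints $x_e$ of the edges form together a triangular lattice of spacing $1$. Each midpoint carries a pillar $D_e$, which up to translation depends only on the direction of $e$. Each site carries a pillar $D_v=v+D(w_v)$, which depends measurably on a random number $w_v\in[-\frac1{10},\frac1{10}]$, called the gap. The solid $\B$ is the union of all the pillars. We fix $\Lambda\geqslant1$ and $m\in[1,\infty]$, and set
\[
 \theta=3-\frac1m\in[2,3].
\]

\begin{assumption}[pillars]\label{AssGeom}
\quad
\begin{enumerate}[(a)]
\item Every pillar is the closure of a connected open set. Moreover, $v\in D_v\subset B(v,\frac9{10})$ and $D_e\subset B(x_e,\frac9{20})$.
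\item (closed throats) If $w_v\leqslant0$, then $D_v$ meets the six pillars $D_e$, $e\ni v$.
\item (open throats) If $w_v>0$ and $e\ni v$, then $\dist(D_v,D_e)\geqslant w_v/\Lambda$. For $0<t\leqslant1$, the points outside $D_v\cup D_e$ that are within distance $t$ of both pillars form a set of area at most $\Lambda t^{1+1/m}$. Finally, $B(v,2)$ contains a rectangle of base at least $w_v^{1/m}/\Lambda$ and height at most $\Lambda w_v$, whose top and bottom lie in the interiors of $D_v$ and of $D_e$ respectively.
\end{enumerate}
\end{assumption}

\begin{assumption}[gaps]\label{AssLaw}
The $w_v$ are independent and identically distributed. Their law is supported by an interval, on which it has a density with values in $[\Lambda^{-1},\Lambda]$. The probability $p=\Pb(w_v>0)$ belongs to $(0,1)$.
\end{assumption}

\begin{remark}[examples]\label{remEx}
Condition (c) describes a throat whose width at abscissa $x$ is of order $w_v+|x|^m$.
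\begin{enumerate}[(i)]
\item If $D_e$ is the disc of radius $\frac25$ and $D_v$ the disc of radius $\frac35-w_v$, then $m=2$ and $\theta=\frac52$.
\item Replace these discs by the inscribed regular hexagons whose vertices point along the lattice directions. Then $m=1$ and $\theta=2$.
\item Take regular hexagons with facing sides, $D_e$ of circumradius $\frac25$ and $D_v$ of inradius $1-\frac{\sqrt3}5-w_v$. Then $m=\infty$ and $\theta=3$.
\end{enumerate}
\end{remark}

\paragraph{The permeability.} We call a random field \emph{stationary} if it is a function of $(w_v)_{v\in\T}$ that commutes with the translations by $n\T$, for some integer $n\geqslant1$. Then $\average{\cdot}$ denotes the expectation of the average over a cell of $n\T$. A field $u\in H^1_{\rm loc}(\R^2)^2$ is \emph{admissible} if it is stationary, divergence free, zero almost everywhere on $\B$, and $\average{|u|^2+|\nabla u|^2}<\infty$. We define $K$ by \eqref{defK}, with the supremum taken over admissible fields. Restricting to $n=1$ gives the same value, as one sees by averaging over finitely many translates.

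A \emph{sample of size $N$} is obtained by drawing independent gaps on $\T/N\T$ and extending them periodically. For a given sample, ``stationary'' means $N\T$-periodic and $\average{\cdot}$ is the average over a period. Formula \eqref{defK} then defines a random matrix $K_N$. Up to the factor of porosity, it is the matrix $A^\ast$ given by the cell problems in \cite{Loz26}.

\begin{theorem}\label{thmMain}
Let Assumptions~\ref{AssGeom} and \ref{AssLaw} hold. Then $K=0$ if $p\leqslant\frac12$, and
\begin{equation}\label{mainest}
 c\,\big(p-\tfrac12\big)^{\theta}\,\mathrm I\ \leqslant\ K\ \leqslant\ C\,\big(p-\tfrac12\big)^{\theta}\,\mathrm I\qquad\text{if }p>\tfrac12 .
\end{equation}
The constants $c,C>0$ depend only on $\Lambda$ and $m$.
\end{theorem}

To state the result for samples, let $\pi_4(N)$ be the probability of four alternating arms from a site to distance $N$ in critical percolation on $\T$ (see Section~\ref{secPerc}). The width of the critical window at scale $N$ is
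\begin{equation}\label{defh}
 h(N)=\frac{1}{N^2\pi_4(N)}=N^{-3/4+o(1)}.
\end{equation}

\begin{theorem}\label{thmSample}
Let Assumptions~\ref{AssGeom} and \ref{AssLaw} hold, let $\delta=p-\frac12\geqslant0$, and let $N$ be a power of $2$.
\begin{enumerate}[(a)]
\item For every $\eta>0$ there is $C=C(\eta,\Lambda,m)$ such that
\[
 \Pb\big(K_N\leqslant C\max\{\delta,h(N)\}^\theta\,\mathrm I\big)\geqslant1-\eta
\]
and, if $\delta\geqslant Ch(N)$, also $\Pb\big(K_N\geqslant C^{-1}\delta^\theta\,\mathrm I\big)\geqslant1-\eta$.
\item For every $a\geqslant1$ there are $c>0$ and $N_0$, depending on $a,\Lambda,m$, such that for $N\geqslant N_0$ and $\delta\leqslant ah(N)$
\[
 \Pb(K_N=0)\geqslant c\qquad\text{and}\qquad\Pb\big(K_N\geqslant c\,h(N)^\theta\,\mathrm I\big)\geqslant c .
\]
\end{enumerate}
\end{theorem}

\begin{remark}[porosity and sample size]
In example (i) of Remark~\ref{remEx}, let all the random radii vary by a common amount. Near the threshold, $p$ and the porosity $\phi$ are both bi-Lipschitz functions of this amount, so that \eqref{mainest} is the law \eqref{HFS}. By Theorem~\ref{thmSample}, a sample has a permeability of the right order with probability close to one precisely when $\delta/h(N)$ is large. The corresponding size is $N=\delta^{-4/3+o(1)}$. At the threshold, the relevant order is $h(N)^\theta=N^{-3\theta/4+o(1)}$, that is $N^{-15/8+o(1)}$ for discs.
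\end{remark}

\begin{remark}[scope]
The values of the arm exponents $\alpha_3=\frac23$ and $\alpha_4=\frac54$ enter through the inequality
\[
 \theta>\frac{2-\alpha_3}{2-\alpha_4}=\frac{16}9,
\]
which holds for every order of contact. We do not know the corresponding inequality for Poisson distributed discs. We also do not prove that $K/(p-\frac12)^\theta$ has a limit.
\end{remark}

\section{Auxiliary results}\label{secLemmas}

Unless other dependences are indicated, $c$ and $C$ denote positive constants depending only on $\Lambda$ and $m$. They never depend on $p$ or on the scales $n$, $N$.

\paragraph{Labels and conductances.} Let $F$ be the distribution function of the gaps and $U_v=1-F(w_v)$. The labels $U_v$ are independent and uniform on $[0,1]$. By Assumption~\ref{AssLaw}, $(p-U_v)_+$ lies between $\Lambda^{-1}(w_v)_+$ and $\Lambda(w_v)_+$. Hence
\begin{equation}\label{deftau}
 \tau_v=(p-U_v)_+^\theta\qquad\text{satisfies}\qquad c\,(w_v)_+^\theta\leqslant\tau_v\leqslant C\,(w_v)_+^\theta,\qquad\tau_v\leqslant1 .
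\end{equation}

\paragraph{Face functions.} A \emph{face function of slope $\xi$} assigns a number $P(f)$ to each face, in such a way that the field equal to $P(f)-\xi\cdot y$ at $y\in f$ is stationary and square integrable. We write $\osc_vP$ for the oscillation of $P$ over the six faces around $v$. For weights $\mu_v\in[0,\infty]$ we set
\[
 \D_\mu(P)=\big\langle\mu_v(\osc_vP)^2\big\rangle ,
\]
where the average is taken over the sites and $\infty\cdot0=0$.

\paragraph{Notations on the lattice.} We identify $\T$ with $\Z^2$ through the coordinates $(i,j)$ and denote by $|\cdot|_\infty$ the maximum norm in these coordinates. The annulus $\A(v;r,R)$ is the set of sites $y$ with $r\leqslant|y-v|_\infty\leqslant R$. A \emph{circuit} is a simple closed lattice path. A circuit in $\A(v;r,R)$ is always understood to surround $v$.

\subsection{From the Stokes problem to face functions}

The two lemmas of this subsection apply to the infinite medium and to samples alike. An admissible field is of the form $u=(\nabla\psi)^\perp$ with $\psi\in H^2_{\rm loc}(\R^2)$, and $|\nabla u|=|\nabla^2\psi|$. The stream function $\psi$ is continuous and constant on every pillar. We denote its values on $D_v$ and $D_e$ by $\psi_v$ and $\psi_e$.

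\begin{lemma}[flux through a throat]\label{lemThroat}
For every admissible $u$ and every $e\ni v$,
\[
 |\psi_v-\psi_e|^2\leqslant C\tau_v\int_{B(v,2)}|\nabla u|^2 .
\]
\end{lemma}

\begin{proof}
If $w_v\leqslant0$, the two pillars meet and $\psi_v=\psi_e$. Otherwise, write the rectangle of Assumption~\ref{AssGeom}(c) as $(0,l)\times(0,H)$ in suitable coordinates. For almost every $x$, the function $\psi(x,\cdot)$ is in $H^2(0,H)$, takes the values $\psi_e$ and $\psi_v$ at the endpoints, and has zero derivative there. Hence
\[
 |\psi_v-\psi_e|^2\leqslant H^3\int_0^H|\partial_y^2\psi(x,y)|^2\,dy .
\]
Average over $x\in(0,l)$ and use $H^3/l\leqslant Cw_v^{3-1/m}\leqslant C\tau_v$.
\end{proof}

\begin{lemma}[two-sided bounds]\label{lemCompare}
Let $P$ be a face function of slope $\xi$, with $|\xi|=1$. Then
\[
 \xi\cdot K\xi\leqslant C\,\D_\tau(P)\qquad\text{and}\qquad\xi^\perp\cdot K\xi^\perp\geqslant\frac{c}{\D_{1/\tau}(P)} .
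\]
\end{lemma}

\begin{proof}
For the first inequality we use $P$ as a pressure. If $u$ is admissible, then on every face
\[
 \int_f\xi\cdot u=\int_{\partial f}\big(\xi\cdot y-P(f)\big)\,u\cdot\nu ,
\]
where $\nu$ is the outer normal. The contribution of each side of $f$ is stationary and integrable, so in the average over the faces we may regroup the terms by edges. The two terms belonging to an edge $e=vv'$ add up, except for the sign, to the jump of $P$ across $e$ times the flux $\psi_v-\psi_{v'}$. The jump is at most $\min\{\osc_vP,\osc_{v'}P\}$, and the flux equals $(\psi_v-\psi_e)+(\psi_e-\psi_{v'})$. By Lemma~\ref{lemThroat},
\[
 |\average{\xi\cdot u}|\leqslant C\Big\langle\osc_vP\sum_{e\ni v}|\psi_v-\psi_e|\Big\rangle\leqslant C\,\D_\tau(P)^{1/2}\average{|\nabla u|^2}^{1/2}.
\]
Inserting this in \eqref{defK} gives the first inequality.

For the second one we use $P$ as a stream function. We may assume $\D_{1/\tau}(P)<\infty$, so that $\osc_vP=0$ whenever $w_v\leqslant0$. Attach to each site and to each edge one of the faces containing it, by a translation invariant rule. Let $\psi_v$ and $\psi_e$ now denote the values of $P$ on these faces. Then
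\begin{equation}\label{psiosc}
 |\psi_v-\psi_e|\leqslant\osc_vP\qquad\text{for }e\ni v .
\end{equation}
Take a smooth partition of unity $\sum_v\zeta(\cdot-v)=1$, with $\zeta$ compactly supported and equal to $1$ on $B(0,\frac{19}{20})$, and set $\Psi=\sum_v\psi_v\,\zeta(\cdot-v)$. Thus $\Psi=\psi_v$ on $B(v,\frac{19}{20})$.

Next, let $w_v>0$ and $e\ni v$. Let $d_v$, $d_e$ be regularized distances to $D_v$, $D_e$ \cite[Chapter VI, Theorem 2]{Stein70}. They are comparable to the true distances, smooth outside the respective pillars, and satisfy $|\nabla^kd|\leqslant Cd^{1-k}$. Fix a smooth function $S:[0,1]\to[0,1]$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$, and put
\[
 \kappa_{v,e}=S\Big(\frac{d_v}{d_v+d_e}\Big).
\]
This function is smooth, equal to $0$ on $D_v$ and to $1$ on $D_e$. Its derivatives vanish except where $d_v$ and $d_e$ are comparable, so $|\nabla^k\kappa_{v,e}|\leqslant C(d_v+d_e)^{-k}$ for $k=1,2$. We have $d_v+d_e\geqslant cw_v$. Splitting according to the dyadic size $t$ of $d_v+d_e$ and using the area bound in Assumption~\ref{AssGeom}(c), we get
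\begin{equation}\label{kappabound}
 \|\kappa_{v,e}\|^2_{H^2(B(x_e,1))}\leqslant C+C\sum_{t\text{ dyadic},\ cw_v\leqslant t\leqslant1}t^{-4}\,t^{1+1/m}\leqslant\frac{C}{\tau_v}.
\end{equation}
Let $\chi$ be a cut-off function supported in $B(0,\frac12)$ and equal to $1$ on $B(0,\frac9{20})$. Define
\[
 \psi=\Psi+\sum_e\chi_e\,(\psi_e-\Psi),\qquad\chi_e=\chi(\cdot-x_e)\prod_{v\in e,\ w_v>0}\kappa_{v,e}.
\]
The $\chi_e$ have disjoint supports, and $\psi=\psi_e$ on $D_e$. We also have $\psi=\psi_v$ on $D_v$. Indeed, $\Psi=\psi_v$ there, and $\chi_e$ vanishes on $D_v$ unless $e\ni v$ and $w_v\leqslant0$, in which case $\psi_e=\psi_v$ by \eqref{psiosc}.

Let us estimate $\nabla^2\psi$ on $B(x_e,\frac12)$, for $e=vv'$. In $B(v,\frac{19}{20})$, the factor $\psi_e-\Psi$ is the constant $\psi_e-\psi_v$ and the derivatives of $\kappa_{v',e}$ are bounded. By \eqref{psiosc} and \eqref{kappabound}, this region contributes at most $C\tau_v^{-1}(\osc_vP)^2$ to $\int|\nabla^2\psi|^2$. The same holds with $v$ and $v'$ exchanged. In the rest of the plane, all the cut-off functions have bounded derivatives, and $|\nabla^2\psi|$ is bounded by $C$ times the sum of $\osc_yP$ over the sites $y$ within a fixed distance. Since $\tau_y\leqslant1$, we conclude that $\average{|\nabla^2\psi|^2}\leqslant C\D_{1/\tau}(P)$.

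Finally, $\psi(y)-\xi\cdot y$ is stationary and square integrable. Hence $u=(\nabla\psi)^\perp$ is admissible and $\average u=\xi^\perp$. Testing \eqref{defK} with the best multiple of $u$ gives the second inequality.
\end{proof}

\subsection{Near-critical percolation}\label{secPerc}

A \emph{configuration} is a set $\omega\subset\T$. Its sites are called open and the other sites closed. We shall use two standard facts of planar topology. An annulus contains either an open circuit or a closed crossing. Each site of the outermost open circuit of an annulus either lies on the outer boundary, or has a neighbour that is joined to the outer boundary by a closed path.

We say that $\omega$ has \emph{three arms} in an annulus if there are two disjoint open crossings and a closed one. It has \emph{four arms} if there are four disjoint crossings, alternately open and closed. Let $\pi_3(r,R)$ and $\pi_4(r,R)$ be the probabilities of these events in $\A(0;r,R)$ for the critical configuration $\{v:U_v\leqslant\frac12\}$. We put $\pi_4(R)=\pi_4(1,R)$ and define $h$ by \eqref{defh}. Finally, $O(n,t)$ is the event that $\{v:U_v\leqslant\frac12+t\}$ contains a circuit in $\A(0;3n,4n)$.

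\begin{lemma}[known estimates]\label{lemKnown}
\quad
\begin{enumerate}[(a)]
\item For every $\eps>0$ there is $C_\eps$ such that, for $1\leqslant r\leqslant R$,
\[
 \pi_3(r,R)\leqslant C_\eps\Big(\frac rR\Big)^{2/3-\eps},\qquad
 C_\eps^{-1}\Big(\frac Rr\Big)^{3/4-\eps}\leqslant\frac{h(r)}{h(R)}\leqslant C_\eps\Big(\frac Rr\Big)^{3/4+\eps}.
\]
\item For every $\eta>0$ there is $a\geqslant1$ such that $\Pb\big(O(n,ah(n))\big)\geqslant1-\eta$ for all large $n$. For every $a\geqslant1$, $\liminf_{n\to\infty}\Pb\big(O(n,-ah(n))\big)>0$.
\item Let $a\geqslant1$ and $j\in\{3,4\}$. Consider the event that some configuration $\omega$ with
\[
 \{U\leqslant\tfrac12-ah(R)\}\subset\omega\subset\{U\leqslant\tfrac12+ah(R)\}
\]
has $j$ arms in $\A(v;r,R)$. Its probability is at most $C_a\pi_j(r,R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) combines the exponents $\alpha_3=\frac23$ and $\alpha_4=\frac54$ of \cite{SW01} with the quasi-multiplicativity of arm probabilities \cite{Kesten87,Nolin08}.

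For (b), let $L(t)$ be the correlation length at the parameters $\frac12\pm t$. Kesten's relation states that $h(L(t))$ is comparable to $t$ \cite{Kesten87,Nolin08}. By (a), if $t=ah(n)$ and $n$ is large, then $n/L(t)$ is bounded above in terms of $a$, and bounded below by a quantity that tends to infinity with $a$. At the parameter $\frac12+t$, a rectangle of size $n$ and fixed shape is crossed with probability at least $1-Ce^{-cn/L(t)}$. At the parameter $\frac12-t$, the Russo--Seymour--Welsh bounds hold up to any fixed multiple of $L(t)$. Both statements can be found in \cite{Nolin08}, and they give (b).

Part (c) is the near-critical stability theorem of Garban, Pete and Schramm, see \cite[Section 2]{GPSb} and \cite[Section 8]{GPSa}. A version for the square lattice was proved earlier in \cite{DSV09}.
\end{proof}

The event in (c) depends only on the labels in the annulus, although $\omega$ may be chosen with knowledge of all the labels. This is what allows us to apply it to pruned configurations.

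\subsection{Circuits with few narrow throats}

The next lemma is the core of the proof.

\begin{lemma}[pruned circuits]\label{lemPrune}
Let $\gamma>\frac{16}9$ and $a\geqslant1$. Let $n\geqslant32$ be a power of $2$ and $|t|\leqslant ah(n)$. On the event $O(n,t)$ one can choose a circuit $\Gamma$ in $\A(0;2n,5n)$, all of whose sites satisfy $U_v\leqslant\frac12+t$, in such a way that
\begin{equation}\label{count}
 \E\,\#\{v\in\Gamma:U_v>\tfrac12-s\}\leqslant C\Big(\frac{s}{h(n)}\Big)^{\gamma}\qquad\text{for all }s\geqslant h(n).
\end{equation}
Here $\Gamma=\varnothing$ outside $O(n,t)$, and $C$ depends only on $\gamma$ and $a$.
\end{lemma}

\begin{proof}
Fix $\eps>0$ so small that $\beta=\frac23-2\eps$ is positive and $(2-\beta)/(\frac34-\eps)\leqslant\gamma$. Let $A\geqslant128$ be a power of $2$, which will be chosen in Step 4 in terms of $\eps$ and $a$. We use the scales
\[
 \ell_j=\frac{n}{32A^j},\qquad j=0,\dots,J,
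\]
where $J$ is the last index such that $\ell_J\geqslant1$. A site is \emph{$j$-marginal} if $U_v>\frac12-h(\ell_j)$.

\emph{Step 1: the pruning.} A $j$-box is a set $z+[-2\ell_j,2\ell_j]^2$ in lattice coordinates, with $z\in2\ell_j\Z^2$. According to the class of $z$ modulo $4\ell_j$, these boxes form four tilings of the plane. Every site is at distance at least $\ell_j$ from the boundary of some $j$-box containing it.

We start from $\omega_0=\{U\leqslant\frac12+t\}$ and perform the stages $j=0,\dots,J$ in this order. Stage $j$ consists of four passes, one for each tiling by $j$-boxes. During a pass we run through the interior sites of each box of the tiling in lexicographic order. We close every open $j$-marginal site, unless this would disconnect two boundary sites of the box that are currently joined by an open path inside the box. A pass therefore changes neither the boundary sites of its boxes nor their connections inside each box.

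Let $\omega_j$ be the configuration before stage $j$, and $\omega_\ast$ the final one. By Lemma~\ref{lemKnown}(a), $h(n)$ and $h(\ell_i)$, $i\leqslant j$, are at most an absolute constant times $h(\ell_j)$. Hence there is $a'$, depending only on $a$, such that every configuration $\omega$ met up to the end of stage $j$ satisfies
\begin{equation}\label{sandwich}
 \{U\leqslant\tfrac12-a'h(\ell_j)\}\subset\omega\subset\{U\leqslant\tfrac12+a'h(\ell_j)\}.
\end{equation}

\emph{Step 2: circuits survive.} We claim that, for any site $x$ and any $r\geqslant40\ell_j$,
\begin{equation}\label{survive}
 \omega_j\text{ has a circuit in }\A(x;r,R)\quad\Longrightarrow\quad\omega_\ast\text{ has a circuit in }\A(x;r-32\ell_j,R+32\ell_j).
\end{equation}
Consider a pass of stage $i\geqslant j$, and an open circuit around $x$ at distance more than $4\ell_i$ from $x$. No box that meets the circuit contains $x$. Each excursion of the circuit into the interior of a box joins two boundary sites of this box. After the pass it can be replaced by an open path in the same box with the same endpoints. Since the box is convex and does not contain $x$, the winding number around $x$ is unchanged. The new closed walk thus contains a circuit around $x$, within distance $4\ell_i$ of the old one. The total displacement is at most $16\sum_{i\geqslant j}\ell_i\leqslant32\ell_j$. In particular the distance to $x$ always stays at least $8\ell_j$, and \eqref{survive} follows.

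On $O(n,t)$, \eqref{survive} with $j=0$ shows that $\omega_\ast$ has a circuit in $\A(0;2n,5n)$. We let $\Gamma$ be the outermost one.

\emph{Step 3: four arms at the scale of the label.} Let $v\in\Gamma$ be $k$-marginal. Then $U_v$ belongs to a deterministic interval of length at most $2a'h(\ell_k)$. During stage $k$, the site $v$ was examined in a box whose boundary is at distance at least $\ell_k$, and it was kept. At that moment, two open paths joined neighbours of $v$ to the boundary of the box, and they lay in different open clusters of the box with $v$ removed. They were therefore separated by two closed paths, and the configuration had four arms in $\A(v;1,\ell_k)$.

Let $F_k(v)$ be the event that $U_v$ lies in the above interval and that some configuration satisfying \eqref{sandwich} with $j=k$ has four arms in $\A(v;1,\ell_k)$. We have shown that $F_k(v)$ occurs. The two conditions in its definition are independent, so Lemma~\ref{lemKnown}(c) gives
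\begin{equation}\label{probF}
 \Pb(F_k(v))\leqslant Ch(\ell_k)\,\pi_4(\ell_k)=C\ell_k^{-2}.
\end{equation}

\emph{Step 4: three arms at the larger scales.} For $v\in\A(0;2n,5n)$, let $\varrho(v)=5n-|v|_\infty$. Let $v\in\Gamma$, and let $1\leqslant j\leqslant J$ satisfy $2\ell_{j-1}\leqslant\varrho(v)$. Since $\Gamma$ is outermost, a path that is closed in $\omega_\ast$ leads from a neighbour of $v$ to distance $\varrho(v)$. Hence $\omega_\ast$ has no circuit in $\A(v;8\ell_j,\ell_{j-1}+32\ell_j)$. By \eqref{survive}, $\omega_j$ has no circuit in $\A(v;40\ell_j,\ell_{j-1})$, so it has a closed crossing of this annulus. It also has two disjoint open crossings, because $\Gamma\subset\omega_j$ passes through $v$ and has diameter larger than $2\ell_0$.

Thus the following event $E_j(v)$ occurs: some configuration satisfying \eqref{sandwich} at the index $j-1$ has three arms in $\A(v;40\ell_j,\ell_{j-1})$. By Lemma~\ref{lemKnown}(a) and (c),
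\begin{equation}\label{probE}
 \Pb(E_j(v))\leqslant C_{a'}C_\eps(40/A)^{2/3-\eps}\leqslant A^{-\beta}.
\end{equation}
Since $a'$ does not depend on $A$, we can now fix $A$ so large that the last inequality holds. From here on, the constants may depend on $A$.

\emph{Step 5: counting.} The events $F_k(v),E_k(v),\dots,E_1(v)$ depend on disjoint sets of labels, so they are independent. As $\varrho(v)\leqslant3n=96\ell_0$, the number of indices $1\leqslant j\leqslant k$ with $2\ell_{j-1}\leqslant\varrho(v)$ is at least $\log_A(\varrho(v)/2\ell_k)-1$. By \eqref{probF} and \eqref{probE},
\[
 \Pb(v\in\Gamma\text{ and }v\text{ is $k$-marginal})\leqslant C\ell_k^{-2}\Big(\frac{\ell_k}{1+\varrho(v)}\Big)^{\beta}.
\]
Each value of $\varrho$ is taken by at most $40n$ sites, and $\beta<1$. Summing over $v$, we obtain
\begin{equation}\label{countk}
 \E\,\#\{v\in\Gamma:v\text{ is $k$-marginal}\}\leqslant C\Big(\frac n{\ell_k}\Big)^{2-\beta}\leqslant C\Big(\frac{h(\ell_k)}{h(n)}\Big)^{\gamma},
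\end{equation}
where the last step uses Lemma~\ref{lemKnown}(a). The same computation without the event $F_J(v)$ gives, since $\ell_J<A$,
\begin{equation}\label{countall}
 \E\,\#\Gamma\leqslant C\Big(\frac{h(\ell_J)}{h(n)}\Big)^{\gamma}.
\end{equation}
Now let $s\geqslant h(n)$. If $s>h(\ell_J)$, then \eqref{count} follows from \eqref{countall}. Otherwise, let $k$ be the first index with $h(\ell_k)\geqslant s$. Then $h(\ell_k)\leqslant Cs$ by Lemma~\ref{lemKnown}(a), and \eqref{count} follows from \eqref{countk}.
\end{proof}

\subsection{From circuits to face functions}

Let $\mu_v\in[0,\infty]$ be a given function of $U_v$, let $M\geqslant0$, and let $n\geqslant32$ be a power of $2$. We divide the plane into the \emph{blocks} $z+[0,n]^2$, $z\in n\Z^2$, in lattice coordinates. The block $z$ is \emph{good} if $\A(z;2n,5n)$ contains a circuit $\Gamma_z$ with
\[
 \sum_{v\in\Gamma_z}\mu_v\leqslant M,
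\]
and \emph{bad} otherwise. In a sample whose size $N\geqslant16n$ is a power of $2$, a block is good with the same probability as in the infinite medium.

\begin{lemma}[renormalization]\label{lemBlocks}
There are absolute constants $\eta_0>0$ and $C$ with the following properties.
\begin{enumerate}[(a)]
\item If a block is bad with probability at most $\eta_0$, then for every unit vector $\xi$ the infinite medium has a face function $P$ of slope $\xi$ with $\D_\mu(P)\leqslant CM$.
\item Under the same hypothesis, let $\lambda\geqslant1$. With probability at least $1-C/\lambda-(N/n)^2e^{-N/n}$, a sample of size $N\geqslant16n$ has, for every unit vector $\xi$, a face function of slope $\xi$ with $\D_\mu(P)\leqslant C\lambda M$.
\item In a sample all of whose blocks are good, there are such face functions with $\D_\mu(P)\leqslant CM$.
\end{enumerate}
\end{lemma}

\begin{proof}
Select the circuits $\Gamma_z$ by a translation invariant rule. Two blocks are adjacent if they touch, and a \emph{bad cluster} is a connected component of the set of bad blocks. Suppose first that all bad clusters in the plane are finite.

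We attach a point $X(f)\in n\T$ to every face. If $f$ is surrounded by at least one of the circuits $\Gamma_z$, then $X(f)$ is the first such $z$ in lexicographic order. Otherwise $f$ lies in a bad block, because $\Gamma_z$ surrounds the block $z$. In this case $X(f)$ is the first block of the corresponding bad cluster. We set $P(f)=\xi\cdot X(f)$.

Suppose that two faces share an edge that belongs to no circuit $\Gamma_z$. Then they are surrounded by the same circuits. If there is no such circuit, they lie in the same bad cluster. In both cases they have the same $X$. Hence $\osc_vP=0$ unless $v$ lies on some $\Gamma_z$.

Let $Z_z$ be one plus the largest number of blocks in a bad cluster that has a block within distance $7n$ of $z$. For the faces $f$ within distance $6n$ of $z$, the distance from $X(f)$ to $f$ is at most $CnZ_z$. In particular $\osc_vP\leqslant CnZ_z$ on $\Gamma_z$, and
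\[
 \sum_{v\in\Gamma_z}\mu_v(\osc_vP)^2\leqslant CMn^2Z_z^2 .
\]
There is one block for $n^2$ sites. Therefore, if $\average{Z_z^2}$ is finite, $P$ is a face function of slope $\xi$ and
\begin{equation}\label{DZ}
 \D_\mu(P)\leqslant CM\average{Z_z^2}.
\end{equation}
This proves (c), since $Z_z=1$ in that case.

Blocks with mutual distances $|z-z'|_\infty>10n$ are good or bad independently, and any $k$ blocks include at least $k/441$ such blocks. At most $64^k$ connected sets of $k$ blocks contain a given block. For $\eta_0$ small, the bad cluster of a given block thus has at least $k$ blocks with probability at most $(64\eta_0^{1/441})^k\leqslant e^{-k}$. So the bad clusters are finite, $\E Z_z^2\leqslant C$, and (a) follows from \eqref{DZ}.

The same tail bound holds on the torus $\T/N\T$. Outside an event of probability $(N/n)^2e^{-N/n}$, all bad clusters of the torus have fewer than $N/n$ blocks. They then lift to finite clusters of the same size in the plane. Part (b) follows from \eqref{DZ} and Markov's inequality.
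\end{proof}

\section{Proof of Theorems~\ref{thmMain} and \ref{thmSample}}\label{secProof}

Fix $\gamma\in(\frac{16}9,2)$, so that $\gamma<\theta$. Let $\eta_0$ be as in Lemma~\ref{lemBlocks}. By Lemma~\ref{lemKnown}(b), there are $a_0\geqslant1$ and a power of two $n_0\geqslant32$ such that
\begin{equation}\label{seed}
 \Pb\big(O(n,a_0h(n))\big)\geqslant1-\frac{\eta_0}2\qquad\text{for }n\geqslant n_0 .
\end{equation}

\paragraph{Choice of the scale.} Assume $\delta=p-\frac12>0$. Let $n\geqslant n_0$ be the smallest power of $2$ such that $a_0h(n)\leqslant\delta/2$. By Lemma~\ref{lemKnown}(a),
\begin{equation}\label{scale}
 2a_0h(n)\leqslant\delta\leqslant Ch(n).
\end{equation}
We apply Lemma~\ref{lemPrune} twice with $t=a_0h(n)$: first to the labels $U_v$, and then to the labels $1-U_v$, which have the same law.

\paragraph{The lower bound.} The first application gives a circuit $\Gamma$ on which $p-U_v\geqslant\delta/2$. Thus $1/\tau_v\leqslant(2/\delta)^\theta$ on $\Gamma$. Moreover, $1/\tau_v\leqslant(2^i\delta)^{-\theta}$ whenever $U_v\leqslant\frac12-2^i\delta$. We split the sites of $\Gamma$ according to the dyadic size of $\frac12-U_v$ and use \eqref{count} and \eqref{scale}:
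\begin{equation}\label{resist}
 \E\sum_{v\in\Gamma}\frac1{\tau_v}\leqslant C\sum_{i\geqslant0}(2^i\delta)^{-\theta}\,\E\,\#\{v\in\Gamma:U_v>\tfrac12-2^i\delta\}\leqslant C\delta^{-\theta}\sum_{i\geqslant0}2^{-i(\theta-\gamma)}\leqslant C\delta^{-\theta}.
\end{equation}
Take $\mu=1/\tau$ and $M=C_1\delta^{-\theta}$. If $C_1$ is large enough, \eqref{seed}, \eqref{resist} and Markov's inequality show that a block is bad with probability at most $\eta_0$. Lemma~\ref{lemBlocks}(a) provides face functions of every unit slope with $\D_{1/\tau}(P)\leqslant C\delta^{-\theta}$. By Lemma~\ref{lemCompare}, $K\geqslant c\,\delta^\theta\,\mathrm I$.

\paragraph{The upper bound.} The second application gives a circuit $\Gamma'$ on which $U_v\geqslant\frac12-\delta/2$, hence $\tau_v\leqslant(2\delta)^\theta$. Now $\tau_v=0$ unless $1-U_v>\frac12-\delta$. By \eqref{count} with $s=\delta$ and by \eqref{scale},
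\begin{equation}\label{barrier}
 \E\sum_{v\in\Gamma'}\tau_v\leqslant(2\delta)^\theta\,\E\,\#\{v\in\Gamma':1-U_v>\tfrac12-\delta\}\leqslant C\delta^\theta .
\end{equation}
As before, a block is bad with probability at most $\eta_0$ for $\mu=\tau$ and $M=C_2\delta^\theta$, if $C_2$ is large. Lemmas~\ref{lemBlocks}(a) and \ref{lemCompare} give $K\leqslant C\delta^\theta\,\mathrm I$.

If $p\leqslant\frac12$, then $\tau_v\leqslant(\frac12+\delta'-U_v)_+^\theta$ for every $\delta'\in(0,\frac12)$. The face functions just constructed for $\delta'$ show that $K\leqslant C(\delta')^\theta\,\mathrm I$. Hence $K=0$, and Theorem~\ref{thmMain} is proved.

\paragraph{Large samples.} Let $\delta\geqslant C_3h(N)$. By \eqref{scale} and Lemma~\ref{lemKnown}(a), the ratio $N/n$ is as large as we wish if $C_3$ is large. We repeat the two preceding arguments with part (b) of Lemma~\ref{lemBlocks} in place of part (a). Choosing $C_3$ and $\lambda$ large in terms of $\eta$, we obtain
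\[
 \Pb\big(C^{-1}\delta^\theta\,\mathrm I\leqslant K_N\leqslant C\delta^\theta\,\mathrm I\big)\geqslant1-\eta
\]
with $C=C(\eta,\Lambda,m)$.

If $\delta<C_3h(N)<\frac12$, we use for the upper bound the face functions constructed for $\delta'=C_3h(N)$. This is legitimate because $\tau_v$ increases with $p$. If $C_3h(N)\geqslant\frac12$, it suffices to know that $K_N\leqslant C\,\mathrm I$. This follows from Lemma~\ref{lemCompare}, with $P(f)$ the value of $\xi\cdot y$ at the centre of $f$. Part (a) of Theorem~\ref{thmSample} is proved.

\paragraph{Samples in the critical window.} Let $0\leqslant\delta\leqslant ah(N)$, with $N$ large. We now take $n=N/16$, so that the sample consists of $256$ blocks and $h(n)$ is comparable to $h(N)$.

By Lemma~\ref{lemKnown}(b) applied to the labels $1-U_v$, the annulus $\A(0;3n,4n)$ contains a circuit on which $U_v\geqslant p$, with probability bounded below in terms of $a$. The block $0$ is then good for $\mu=\tau$ and $M=0$. Being good is an increasing event in the labels. By the Harris inequality, all the blocks are good with probability bounded below. In that case Lemmas~\ref{lemBlocks}(c) and \ref{lemCompare} give $K_N=0$.

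Next, $O(n,-h(n))$ has probability at least some $c_1>0$. Lemma~\ref{lemPrune} with $t=-h(n)$ gives a circuit on which $p-U_v\geqslant h(n)$. The computation \eqref{resist}, with $h(n)$ in place of $\delta$, bounds the expected sum of $1/\tau_v$ over this circuit by $Ch(n)^{-\theta}$. Hence a block is good with probability at least $c_1/2$ for $\mu=1/\tau$ and $M=C_4h(N)^{-\theta}$, if $C_4$ is large. This event is decreasing in the labels, so all the blocks are good with probability at least $(c_1/2)^{256}$. In that case Lemmas~\ref{lemBlocks}(c) and \ref{lemCompare} give $K_N\geqslant c\,h(N)^\theta\,\mathrm I$. This completes the proof of Theorem~\ref{thmSample}.\hfill$\Box$

\begin{thebibliography}{99}

\bibitem{allaire89} G.~Allaire, \emph{Homogenization of the Stokes flow in a connected porous medium}, Asymptotic Anal., 2 (1989), pp.~203--222.

\bibitem{AHL71} V.~Ambegaokar, B.~I. Halperin, and J.~S. Langer, \emph{Hopping conductivity in disordered systems}, Phys. Rev. B, 4 (1971), pp.~2612--2620.

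\bibitem{BK96} A.~Yu. Beliaev and S.~M. Kozlov, \emph{Darcy equation for random porous media}, Comm. Pure Appl. Math., 49 (1996), pp.~1--34.

\bibitem{BP98} L.~Borcea and G.~C. Papanicolaou, \emph{Network approximation for transport properties of high contrast materials}, SIAM J. Appl. Math., 58 (1998), pp.~501--539.

\bibitem{CC86} J.~T. Chayes and L.~Chayes, \emph{Bulk transport properties and exponent inequalities for random resistor and flow networks}, Comm. Math. Phys., 105 (1986), pp.~133--152.

\bibitem{Coniglio81} A.~Coniglio, \emph{Thermal phase transition of the dilute $s$-state Potts and $n$-vector models at the percolation threshold}, Phys. Rev. Lett., 46 (1981), pp.~250--253.

\bibitem{DHS17} M.~Damron, J.~Hanson, and P.~Sosoe, \emph{On the chemical distance in critical percolation}, Electron. J. Probab., 22 (2017), paper no.~75.

\bibitem{DSV09} M.~Damron, A.~Sapozhnikov, and B.~V\'agv\"olgyi, \emph{Relations between invasion percolation and critical percolation in two dimensions}, Ann. Probab., 37 (2009), pp.~2297--2331.

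\bibitem{FHS87} S.~Feng, B.~I. Halperin, and P.~N. Sen, \emph{Transport properties of continuum systems near the percolation threshold}, Phys. Rev. B, 35 (1987), pp.~197--214.

\bibitem{GPSa} C.~Garban, G.~Pete, and O.~Schramm, \emph{The scaling limits of near-critical and dynamical percolation}, J. Eur. Math. Soc., 20 (2018), pp.~1195--1268.

\bibitem{GPSb} C.~Garban, G.~Pete, and O.~Schramm, \emph{The scaling limits of the minimal spanning tree and invasion percolation in the plane}, Ann. Probab., 46 (2018), pp.~3501--3557.

\bibitem{Grassberger99} P.~Grassberger, \emph{Conductivity exponent and backbone dimension in 2-d percolation}, Physica A, 262 (1999), pp.~251--263.

\bibitem{HFS85} B.~I. Halperin, S.~Feng, and P.~N. Sen, \emph{Differences between lattice and continuum percolation transport exponents}, Phys. Rev. Lett., 54 (1985), pp.~2391--2394.

\bibitem{Keller64} J.~B. Keller, \emph{Viscous flow through a grating or lattice of cylinders}, J. Fluid Mech., 18 (1964), pp.~94--96.

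\bibitem{Kesten87} H.~Kesten, \emph{Scaling relations for 2D-percolation}, Comm. Math. Phys., 109 (1987), pp.~109--156.

\bibitem{KS79} P.~M. Kogut and J.~P. Straley, \emph{Distribution-induced non-universality of the percolation conductivity exponents}, J. Phys. C, 12 (1979), pp.~2151--2159.

\bibitem{Loz26} A.~Lozinski, \emph{Quantitative homogenization of Stokes flow in a perforated domain under low regularity of data and geometry}, arXiv:2611.21037, 2026.

\bibitem{MGM86} J.~Machta, R.~A. Guyer, and S.~M. Moore, \emph{Conductivity in percolation networks with broad distributions of resistances}, Phys. Rev. B, 33 (1986), pp.~4818--4825.

\bibitem{MZ05} G.~J. Morrow and Y.~Zhang, \emph{The sizes of the pioneering, lowest crossing and pivotal sites in critical percolation on the triangular lattice}, Ann. Appl. Probab., 15 (2005), pp.~1832--1886.

\bibitem{Nolin08} P.~Nolin, \emph{Near-critical percolation in two dimensions}, Electron. J. Probab., 13 (2008), pp.~1562--1623.

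\bibitem{RMVK} M.~Residori, S.~Mandal, A.~Voigt, and C.~Kurzthaler, \emph{Flow through porous media at the percolation transition}, arXiv:2405.12381, 2024.

\bibitem{RT89} J.~Rubinstein and S.~Torquato, \emph{Flow in random porous media: mathematical formulation, variational principles, and rigorous bounds}, J. Fluid Mech., 206 (1989), pp.~25--46.

\bibitem{shen22} Z.~Shen, \emph{Sharp convergence rates for Darcy's law}, Comm. Partial Differential Equations, 47 (2022), pp.~1098--1123.

\bibitem{SW01} S.~Smirnov and W.~Werner, \emph{Critical exponents for two-dimensional percolation}, Math. Res. Lett., 8 (2001), pp.~729--744.

\bibitem{Stein70} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\bibitem{Straley82} J.~P. Straley, \emph{Non-universal threshold behaviour of random resistor networks with anomalous distributions of conductances}, J. Phys. C, 15 (1982), pp.~2343--2346.

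\bibitem{Tartar80} L.~Tartar, \emph{Incompressible fluid flow in a porous medium: convergence of the homogenization process}, appendix to E.~S\'anchez-Palencia, Non-Homogeneous Media and Vibration Theory, Lecture Notes in Physics 127, Springer, 1980.

\end{thebibliography}

\end{document}
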